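\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,bm,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bG}{\bm{\Gamma}}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title{Systems of bihomogeneous forms in lopsided boxes: the optimal range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the integer solutions of $R$ bihomogeneous equations of total degree $d\geq 3$ in a product of two boxes of sizes $P_1$ and $P_2$. For smooth complete intersections with at least $(d2^{d-1}-1)R$ variables in each group, we prove a formula valid for all $P_1$ and $P_2$, in which the trivial solutions form a second main term. When the two groups have the same number of variables, it follows that the Hardy--Littlewood asymptotic holds exactly until the trivial solutions take over. This sharpens a theorem of Hochfilzer for bidegree $(2,1)$ and extends it to all higher bidegrees.
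\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Birch's theorem~\cite{birch} counts the integer zeros of $R$ forms of equal degree when the number of variables is at least of order $R^2$. For quadratic and cubic forms Rydin Myerson~\cite{rm2,rm3} reduced this to a linear function of $R$, and for quadratic forms Kim and Yeon~\cite{kimyeon} have recently reached $4R+1$. For bihomogeneous forms there is a second question, namely how different in size the two groups of variables may be. In this paper we answer it under a hypothesis that is linear in $R$.

Let $F=(F_1,\dots,F_R)$ be forms with integer coefficients in $x=(x_1,\dots,x_{n_1})$ and $y=(y_1,\dots,y_{n_2})$, all of bidegree $(d_1,d_2)$ with $d_1,d_2\geq1$, and put $d=d_1+d_2$. They cut out a variety $V\subset\PP^{n_1-1}\times\PP^{n_2-1}$. For boxes $\cB_i\subset[-1,1]^{n_i}$ and $P_1,P_2>1$ let
\[
N(P_1,P_2)=\#\{(x,y)\in\Z^{n_1}\times\Z^{n_2}: x\in P_1\cB_1,\ y\in P_2\cB_2,\ F(x,y)=0\}.
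\]
We write $P=P_1^{d_1}P_2^{d_2}$ and $P_*=\min\{P_1,P_2\}$, and define $b,u\geq1$ by $P_1=P_*^b$ and $P_2=P_*^u$. The Hardy--Littlewood prediction is
\begin{equation}\label{eq.HL}
N(P_1,P_2)=P_1^{n_1-d_1R}P_2^{n_2-d_2R}\bigl(\sigma+O(P_*^{-\delta})\bigr)
\end{equation}
for some $\delta>0$, where $\sigma$ is the product of the singular series and the singular integral.

Schindler~\cite{sch1} proved~\eqref{eq.HL} if two Birch-type singular loci have codimension greater than
\begin{equation}\label{eq.schindler}
2^{d-2}\max\{R(R+1)(d-1),\,(bd_1+ud_2)R\}.
\end{equation}
In particular $n_1$ and $n_2$ have to exceed this quantity. Hochfilzer~\cite{hoch} removed the quadratic dependence on $R$ in bidegrees $(1,1)$ and $(2,1)$. For a smooth complete intersection of bidegree $(2,1)$, his Theorem~1.2 gives~\eqref{eq.HL} when
\begin{equation}\label{eq.hoch}
n_1>(16b+8u+1)R\quad\text{and}\quad n_2>(8b+4u+1)R.
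\end{equation}
He also observed that the solutions with $x=0$ or $y=0$ force a condition of the type $n_i>(bd_1+ud_2)R$. We show that, once there are enough variables, no other restriction on $b$ and $u$ is needed.

Let $\Sigma$ be the set of complex points of $V$ at which the Jacobian matrix of $F$ has rank less than $R$. With the convention $\dim\emptyset=-1$, put
\[
s=1+\dim\Sigma,\qquad n=\min\{n_1,n_2\}-s.
\]
Thus $n=\min\{n_1,n_2\}$ for a smooth complete intersection. We call a solution $(x,y)$ \emph{trivial} if $F(x,\cdot)$ or $F(\cdot,y)$ vanishes identically, and write $N_0(P_1,P_2)$ for the contribution of the trivial solutions to $N(P_1,P_2)$.

\begin{theorem}\label{thm.main}
Suppose that $d\geq3$ and
\begin{equation}\label{eq.hyp}
n\geq(d2^{d-1}-1)R.
\end{equation}
Then there is a $\delta>0$ such that, uniformly for all $P_1,P_2>1$,
\[
N(P_1,P_2)=\sigma P_1^{n_1-d_1R}P_2^{n_2-d_2R}+N_0(P_1,P_2)+O\bigl(P_1^{n_1}P_2^{n_2}(P^{-R}+P_*^{-n})P_*^{-\delta}\bigr),
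\]
and $N_0(P_1,P_2)\ll P_1^{n_1}P_2^{n_2}P_*^{-n}$. We have $\sigma>0$ if $F$ has a non-singular real zero in the interior of $\cB_1\times\cB_2$ and a non-singular $p$-adic zero for every prime $p$.
\end{theorem}

\begin{corollary}\label{cor.range}
Suppose that $d\geq3$ and that~\eqref{eq.hyp} holds. Fix $b$ and $u$. Then~\eqref{eq.HL} holds if
\begin{equation}\label{eq.sharp}
n>(bd_1+ud_2)R.
\end{equation}
Suppose in addition that $s=0$, $n_2\leq n_1$ and $P_2\leq P_1$, that $0\in\cB_2$, and that $\cB_1$ has positive volume. Then~\eqref{eq.HL} holds only if~\eqref{eq.sharp} does.
\end{corollary}

Indeed, \eqref{eq.sharp} says that $P_*^{-n}$ is smaller than $P^{-R}$ by a power of $P_*$. If it fails in the situation of the second assertion, then $N_0\gg P_1^{n_1}\geq P_1^{n_1}P_2^{n_2}P^{-R}$, while the error term in the theorem is $O(P_1^{n_1}P_2^{-\delta})$.

For smooth complete intersections of bidegree $(2,1)$ we may therefore replace~\eqref{eq.hoch} by
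\[
\min\{n_1,n_2\}>(2b+u)R\quad\text{and}\quad\min\{n_1,n_2\}\geq11R.
\]
The first condition is best possible, and it implies the second when $2b+u\geq11$. For $P_1=P_2$ and $n_1=n_2$ the requirement drops from $25R+1$ to $11R$. In any bidegree with $d\geq3$, the corollary contains the smooth case of Schindler's theorem as soon as $R\geq2$. It makes the first term of~\eqref{eq.schindler} linear in $R$ and removes the factor $2^{d-2}$ from the second. For singular $V$ our hypothesis is not directly comparable with those of~\cite{hoch,sch1}.

Theorem~\ref{thm.main} also describes what happens beyond the range~\eqref{eq.sharp}. Let $s=0$ and $n_1=n_2=n$. By Lemma~\ref{lem.strata} the trivial solutions are then those with $x=0$ or $y=0$. If both boxes contain the origin and $\sigma>0$, we obtain
\[
N(P_1,P_2)=\bigl(\sigma P_1^{n-d_1R}P_2^{n-d_2R}+\operatorname{vol}(\cB_1)P_1^n+\operatorname{vol}(\cB_2)P_2^n\bigr)\bigl(1+O(P_*^{-\delta})\bigr)
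\]
with no restriction at all on $P_1$ and $P_2$.

We do not expect the constant in~\eqref{eq.hyp} to be optimal. In bidegree $(2,1)$ one would hope that~\eqref{eq.sharp} alone suffices, which for $P_1=P_2$ would mean $n>3R$. We have not been able to prove this when $n<11R$.

\subsection{The method}
Suppose that $P_1\geq P_2$. As in~\cite{sch2}, we study the exponential sum over $x$ for each $y$ separately. Hence the saving $P_2^{-n}$ coming from the scarcity of degenerate fibres is not weakened by Cauchy's inequality. For each $y$ we bound the measure of the set on which the sum is large, by showing that two of its points cannot differ by a fraction with a suitable prime denominator. This bound does not detect the size of $y$, and so it loses a factor $P_2^{d_2R}$. The loss only matters where the sum is very large. There we multiply the frequency by a prime power, which reduces the problem injectively to boxes of equal size, and for those we can afford to average over $y$. When $F$ is linear in one group of variables, a monotonicity property of lattice point counts covers the remaining boxes.

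The use of repulsion between large values to bound a measure is due to M\"uller~\cite{mueller} and Rydin Myerson~\cite{rm2}, who work with small real differences. According to~\cite[\S1]{yeon}, Rydin Myerson has also developed a ``$p$-adic repulsion'' for forms of differing degrees. We have not seen that work, and we claim no priority for the idea of using non-archimedean differences.

\subsection*{Conventions}
From now on we write
\[
X=P_1,\quad Y=P_2,\quad k=d_1,\quad l=d_2,\quad K=2^{k-1},\quad L=2^{l-1},\quad g=n-R+1.
\]
We always assume~\eqref{eq.hyp}, which gives
\begin{equation}\label{eq.g}
g>(2dKL-2)R.
\end{equation}
Since $d\geq3$, we may and do assume $k\geq2$, except in Lemma~\ref{lem.strata}.

A box is a product of closed intervals, possibly empty. Until Section~\ref{sec.linear} we allow $\cB_i\subset[-2,2]^{n_i}$. Implied constants may depend on $F$ and on the arbitrarily small number $\varepsilon>0$, but not on the boxes. The constant $\delta>0$ depends only on $d,R,n_1,n_2$ and may decrease from line to line. We write $|\cdot|$ for the maximum norm, $|\cdot|_2$ for the Euclidean norm, $e(z)=e^{2\pi iz}$ and $\T=\R/\Z$.

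We often use the following standard bound, valid over any field. An affine variety of dimension $h$ and bounded degree has $O(B^h)$ points in a product of sets of cardinality at most $B$.

\section{Multilinear forms}
For $A>0$ and $v\in\R^N$ put $w_A(v)=A^{-N}\exp(-\pi|v|_2^2/A^2)$. By Poisson summation,
\begin{equation}\label{eq.poisson}
\Bigl|\sum_{v\in\Z^N}w_A(v+c)e(\xi\cdot v)\Bigr|\leq\sum_{z\in\Z^N}\exp(-\pi A^2|\xi-z|_2^2)=\sum_{v\in\Z^N}w_A(v)e(\xi\cdot v)
\end{equation}
for all $c,\xi\in\R^N$. Let $\Gamma$ be a real $m$-linear form on $\R^{N_1}\times\dots\times\R^{N_m}$, where $m\geq2$. For $\bm A=(A_1,\dots,A_m)$ we define
\[
\Psi(\Gamma;\bm A)=\sum_{v_1,\dots,v_m}w_{A_1}(v_1)\cdots w_{A_m}(v_m)\,e(\Gamma(v_1,\dots,v_m)),
\]
the sum being over integer vectors. This is positive by~\eqref{eq.poisson}, and it is $O(1)$ if all $A_i\geq1$. In this section implied constants never depend on $\Gamma$.

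The second part of the first lemma is a version of Davenport's shrinking lemma, in the asymmetric form found by Schindler~\cite[Lemma~3.1]{sch1}.

\begin{lemma}\label{lem.shrink}
\textup{(i)} If $A_i'\asymp A_i$ for all $i$, then $\Psi(\Gamma;\bm A')\asymp\Psi(\Gamma;\bm A)$.

\textup{(ii)} Let $1\leq B\leq\min_iA_i$ and $A^*=A_1\cdots A_m/B^{m-1}$. Let $\bm B_i$ have $i$-th entry $A^*$ and all other entries $B$. Then $\Psi(\Gamma;\bm A)\ll\sum_{i=1}^m\Psi(\Gamma;\bm B_i)$.
\end{lemma}

\begin{proof}
Fix all variables except $v_i$ and $v_j$, so that $\Gamma=v_j\cdot Hv_i$ for a real matrix $H$. Consider the lattice
\[
\Lambda=\{(v/A_i,\,A_j(Hv-z)):v\in\Z^{N_i},\ z\in\Z^{N_j}\},
\]
with successive minima $\lambda_h$. It has $\asymp\prod_h(1+t/\lambda_h)$ points in the ball of radius $t$ about the origin~\cite[Lemma~12.4]{dav}. Hence
\[
\vartheta(t):=\sum_{\omega\in\Lambda}\exp(-\pi|\omega|_2^2/t^2)\asymp\prod_h(1+t/\lambda_h).
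\]
By~\eqref{eq.poisson}, the weighted sum over $v_i,v_j$ with parameters $tA_i,A_j/t$ equals $(tA_i)^{-N_i}\vartheta(t)$.

Changing $A_i$ alone by a bounded factor changes all lengths in $\Lambda$ by bounded factors. Since $\vartheta(t)\asymp\vartheta(1)$ for $t\asymp1$, summing over the other variables gives (i).

The function $t^{-N_i}\prod_h(1+t/\lambda_h)$ is convex in $\log t$, so on any interval it is largest at an endpoint. If $A_i,A_j>B$, we apply this to $[B/A_i,A_j/B]$ and sum over the other variables. This bounds $\Psi(\Gamma;\bm A)$ by two sums of the same kind, each with the same product of parameters and with one more parameter equal to $B$. Iterating gives (ii).
\end{proof}

The next argument adapts Lovett's proof that analytic rank over a finite field is subadditive~\cite{lovett}.

\begin{lemma}\label{lem.positive}
\textup{(i)} If all $A_i\geq1$, then $\Psi(\Gamma;\bm A)\Psi(\Gamma';\bm A)\ll\Psi(\Gamma-\Gamma';\bm A)$.

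\textup{(ii)} Let $q$ be a positive integer, and let $\bm A'$ arise from $\bm A$ by dividing one entry by $q$. Then $\Psi(\Gamma;\bm A)\leq\Psi(q\Gamma;\bm A')$.
\end{lemma}

\begin{proof}
Let $f$ be a real polynomial of degree at most one in each vector $v_i$, with $m$-linear part $\Gamma$. We claim that for any real vectors $c_i$,
\begin{equation}\label{eq.centre}
\Bigl|\sum_{v_1,\dots,v_m}e(f(v_1,\dots,v_m))\prod_iw_{A_i}(v_i+c_i)\Bigr|\leq\Psi(\Gamma;\bm A).
\end{equation}
Applying~\eqref{eq.poisson} to the sum over $v_1$ replaces $c_1$ by $0$ and deletes the terms of $f$ that do not involve $v_1$. Doing the same for $v_2,\dots,v_m$ in turn proves the claim.

For (i), expand $\Psi(\Gamma;\bm A)\overline{\Psi(\Gamma';\bm A)}$ and write the second set of variables as $v_i+h_i$. We have
\[
w_A(v)w_A(v+h)=w_{A/\sqrt2}(v+h/2)\,w_{\sqrt2A}(h).
\]
For fixed $h_1,\dots,h_m$ the phase has $m$-linear part $\Gamma-\Gamma'$. So~\eqref{eq.centre} gives the bound $O(\Psi(\Gamma-\Gamma';\bm A/\sqrt2))$, and Lemma~\ref{lem.shrink}(i) finishes the proof. For (ii), split the relevant variable into residue classes modulo $q$ and apply~\eqref{eq.centre} to each class.
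\end{proof}

Let $\bG$ be the system of $R$ integral $d$-linear forms which are symmetric in their first $k$ and in their last $l$ arguments and satisfy $\bG(x,\dots,x,y,\dots,y)=k!\,l!\,F(x,y)$. For fixed $y$, let $\bG_y$ be the system of symmetric $k$-linear forms with $\bG_y(x,\dots,x)=k!\,F(x,y)$. For $\alpha\in\T^R$ and $y\in\Z^{n_2}$ put
\begin{gather*}
S_y(\alpha)=X^{-n_1}\sum_{x\in X\cB_1}e(\alpha\cdot F(x,y)),\qquad S(\alpha)=Y^{-n_2}\sum_{y\in Y\cB_2}S_y(\alpha),\\
\psi_y(\alpha)=\Psi(\alpha\cdot\bG_y;X,\dots,X),\qquad\Psi(\alpha)=\Psi(\alpha\cdot\bG;X,\dots,X,Y,\dots,Y).
\end{gather*}
We abbreviate $Y^{-n_2}\sum_{|y|\leq2Y}$ to $\E_y$.

\begin{lemma}\label{lem.weyl}
We have $|S_y(\alpha)|\ll X^\varepsilon\psi_y(\alpha)^{1/K}$ and $\E_y\psi_y(\alpha)\ll Y^\varepsilon\Psi(\alpha)^{1/L}$. Consequently $|S(\alpha)|\ll P^\varepsilon\Psi(\alpha)^{1/(KL)}$.
\end{lemma}

\begin{proof}
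Let $f$ be a real form of degree $m\geq2$ in $N$ variables, and let $\Gamma_f$ be the symmetric multilinear form with $\Gamma_f(v,\dots,v)=m!f(v)$. Weyl's inequality~\cite[Lemmas~2.1 and~2.2]{birch} states that, uniformly in $f$ and in boxes $\cB\subset[-2,2]^N$,
\[
\Bigl|A^{-N}\sum_{v\in A\cB}e(f(v))\Bigr|^{2^{m-1}}\ll A^{-(m-1)N+\varepsilon}M.
\]
Here $M$ counts the integer vectors $|v_1|,\dots,|v_{m-1}|\leq A$ for which every coefficient of the linear form $\Gamma_f(v_1,\dots,v_{m-1},\cdot)$ is within $1/A$ of an integer. By~\eqref{eq.poisson} the right hand side is $O(A^\varepsilon\Psi(\Gamma_f;A,\dots,A))$. This gives the first bound.

If $l\geq2$, the second bound follows on taking the sum over $y$ inside, applying the same inequality to it, and using H\"older's inequality. If $l=1$, it follows from $\psi_y\geq0$ and the fact that $Y^{-n_2}\ll w_Y(y)$ for $|y|\leq2Y$. A further use of H\"older's inequality gives the last bound.
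\end{proof}

\section{Geometric preliminaries}
Put $G=\beta\cdot F(x,y)$, where $\beta\in\C^R$. For $y\in\C^{n_2}$ we define
\[
\rho(y)=\min_{\beta\neq0}\codim\{x\in\C^{n_1}:\nabla_xG=0\},\qquad j(y)=\codim\{x\in\C^{n_1}:F(x,y)=0\},
\]
the empty set having infinite codimension. Thus $0\leq j(y)\leq R$, and $j(y)=0$ means that $F(\cdot,y)$ vanishes identically. The following lemma rests on a tangency argument of the kind used by Katz in the appendix to~\cite{hooley}. It holds for all $k,l\geq1$, and hence also with $x$ and $y$ interchanged.

\begin{lemma}\label{lem.strata}
\textup{(i)} For $r\geq0$, the set $\{y:\rho(y)\leq r\}$ has codimension at least $g-r$.

\textup{(ii)} For $0\leq j<R$, the set $\{y:j(y)\leq j\}$ has codimension at least $n-j$.
\end{lemma}

\begin{proof}
We use generic smoothness in the following form. Let $W\to T$ be a morphism of reduced complex varieties, with $T$ irreducible, and let $t\in T$ be general. Then at a dense set of points of the fibre $W_t$, every tangent vector to $T$ at $t$ lifts to a tangent vector to $W$.

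(i) We may assume $r<g$, and we may ignore the point $y=0$. Consider the pairs $t=(\beta,y)$ with $\beta\neq0$ and $y\neq0$ for which $\{x:\nabla_xG=0\}$ has codimension at most $r$. Let $T$ be an irreducible component of this set, of codimension $c$ in $\C^{R+n_2}$, and let
\[
W=\{(t,x)\in T\times\C^{n_1}:\nabla_xG=0\}.
\]
By Euler's identity $G$ vanishes on $W$. Differentiating, we see that for general $t$ the covector $\nabla_tG$ annihilates the tangent space of $T$ at every point of the cone $W_t$. On $W_t$ the condition $\nabla_tG=0$ is therefore given by $c$ forms of degree $k$ in $x$, and it defines a cone of dimension at least $n_1-r-c$.

Since $\nabla_\beta G=F$, every $x\neq0$ in this cone gives a point $(x,y)$ of $\Sigma$. Hence $n_1-r-c\leq s$, and $c\geq n-r$. As $T$ is stable under scaling of $\beta$, its image in $\C^{n_2}$ has codimension at least $c-R+1\geq g-r$.

(ii) Suppose that the set has an irreducible component $T$ of codimension $c<n-j$. Let
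\[
W=\{(y,x,\beta)\in T\times\PP^{n_1-1}\times\PP^{R-1}:F=0,\ \nabla_xG=0\},
\]
and take $y\in T$ general, so that $y\neq0$. Along a component of $\{x:F(x,y)=0\}$ of codimension less than $R$, the matrix $\partial F/\partial x$ has rank less than $R$. So the image of $W_y$ in $\PP^{n_1-1}$ has dimension at least $n_1-j-1\geq c+s$. Cutting by $s$ general hyperplanes in $x$, we get a closed subset $W'\subset W_y$ of dimension at least $c$ on which $(x,y)\notin\Sigma$.

Differentiating $F=0$ along $W$ and multiplying by $\beta$ shows that $\nabla_yG$ annihilates the tangent space of $T$ at every point of $W_y$. On $W'$ the condition $\nabla_yG=0$ is thus given by $c$ forms of bidegree $(k,1)$ in $(x,\beta)$. These are sections of an ample line bundle, so they have a common zero on $W'$. At that zero $(x,y)\in\Sigma$, which is a contradiction.
\end{proof}

For a multilinear form $\Gamma$ over a field, let $Z_i(\Gamma)$ be the variety of tuples $(v_h)_{h\neq i}$ for which $\Gamma$ vanishes identically in $v_i$. We call $\min_i\codim Z_i(\Gamma)$ the \emph{rank} of $\Gamma$; this is the geometric rank of~\cite{kmz}. A prime $q$ is \emph{$r$-good} for a system of $R$ integral multilinear forms if every non-trivial $\mathbb F_q$-linear combination of their reductions modulo $q$ has rank at least $r$.

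\begin{lemma}\label{lem.primes}
\textup{(i)} For $\beta\in\C^R\setminus\{0\}$ the form $\beta\cdot\bG$ has rank at least $g$. Every sufficiently large prime is $g$-good for $\bG$.

\textup{(ii)} Let $Y$ be sufficiently large and let $y\in\Z^{n_2}$ satisfy $|y|\leq2Y$. Then every interval $[Z,2Z]$ with $Z\geq Y^{1/L}$ contains a prime that is $\rho(y)$-good for $\bG_y$.
\end{lemma}

\begin{proof}
The codimension of a cone is at least the codimension of its intersection with a linear subspace, measured in that subspace. We apply this to $Z_i$ and the subspace on which all $x$-arguments agree and all $y$-arguments agree. In characteristic zero or greater than $d$, it shows that the rank of $\beta\cdot\bG_y$ is at least the codimension of $\{x:\nabla_xG=0\}$. It also shows that the rank of $\beta\cdot\bG$ is at least the smaller of the codimensions of $\{(x,y):\nabla_xG=0\}$ and $\{(x,y):\nabla_yG=0\}$. Over $\C$ both of these are at least $g$, by Lemma~\ref{lem.strata}(i) and its symmetric counterpart.

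The dimension of a cone is upper semicontinuous in families, and $\PP^{R-1}_\Z$ is proper. So the points of $\operatorname{Spec}\Z$ over which some $\beta\cdot\bG$ has rank less than $g$ form a closed set. It omits the generic point, so it is finite. This proves (i).

Likewise, for each $r\leq n_1$, the points $y$ of $\mathbb A^{n_2}_\Z$ over which $\{x:\nabla_xG=0\}$ has codimension less than $r$ for some $\beta\neq0$ form a closed set. It is defined by finitely many integer polynomials. If $y\in\Z^{n_2}$ and $\rho(y)=r$, one of these takes a non-zero value $D\ll Y^{O(1)}$ at $y$. Every prime $q>d$ not dividing $D$ is then $r$-good for $\bG_y$. Only $O(1)$ primes $q\geq Y^{1/L}$ divide $D$, and (ii) follows.
\end{proof}

\section{The auxiliary inequality}
In this section $\bm\Theta$ is any system of $R$ integral $m$-linear forms, where $m\geq2$, and $r\geq1$. All constants are independent of the coefficients of $\bm\Theta$. We write $C$ for a sufficiently large constant, which remains fixed in the rest of the paper.

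\begin{proposition}\label{prop.aux}
Let $1\leq B\leq\min_iA_i$ and $A^*=A_1\cdots A_m/B^{m-1}$. Let $q$ be an $r$-good prime with $B\leq q\leq2A^*$. Then for every $a\in\Z^R$ with $a\not\equiv0\pmod q$ we have
\[
\Psi(q^{-1}a\cdot\bm\Theta;\bm A)\ll B^{-r}.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem.shrink}(ii) we may assume $\bm A=\bm B_i$. Write $v=(v_h)_{h\neq i}$, and let $\xi(v)\in\Z^{N_i}$ be the coefficient vector of $a\cdot\bm\Theta$ as a linear form in $v_i$. Applying~\eqref{eq.poisson} to $v_i$ and using $A^*\geq q/2$, we obtain
\[
\Psi(q^{-1}a\cdot\bm\Theta;\bm B_i)\leq\sum_{z\in\Z^{N_i}}\exp(-\pi|z|_2^2/4)\sum_{v:\ \xi(v)\equiv z\ (q)}w_B(v).
\]
Detect the congruence by additive characters. Since $\xi$ is multilinear, each resulting sum over $v$ is non-negative by~\eqref{eq.poisson}. So the inner sum above is largest when $z=0$. It then runs over the points of a variety modulo $q$ of bounded degree and of codimension at least $r$. Split the range of $v$ into cubes of side $\lfloor B\rfloor\leq q$. The variety contains a proportion $O(B^{-r})$ of each cube, and summing the weights over the cubes gives the result.
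\end{proof}

\begin{corollary}\label{cor.level}
Let $A=\min_iA_i\geq1$, and suppose that every interval $[Z,2Z]$ with $Z\geq A$ contains an $r$-good prime. Then for $\tau\geq CA^{-r/2}$ we have
\[
\meas\{\alpha\in\T^R:\Psi(\alpha\cdot\bm\Theta;\bm A)\geq\tau\}\ll(A_1\cdots A_m)^{-R}\tau^{-2(m-1)R/r}.
\]
\end{corollary}

\begin{proof}
The set is empty if $\tau>C$. Otherwise put $B=(C/\tau)^{2/r}\in[1,A]$. Then $A^*\geq A$, so there is an $r$-good prime $q\in[A^*,2A^*]$. Suppose that two points of the set differ by $a/q$, where $a\not\equiv0\pmod q$. Then Lemma~\ref{lem.positive}(i) and Proposition~\ref{prop.aux} give $C^2B^{-r}=\tau^2\ll B^{-r}$, which is false for large $C$. Hence the $q^R$ translates of the set by the points $a/q$ are disjoint, and its measure is at most $q^{-R}\leq(A^*)^{-R}$.
\end{proof}

\begin{corollary}\label{cor.inject}
Let $X\geq Y\geq1$, and let $q\in[X/Y,2X/Y]$ be an $r$-good prime. Then
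\[
\Psi(\alpha\cdot\bm\Theta;X,\dots,X)\ll\Psi(q^m\alpha\cdot\bm\Theta;Y,\dots,Y).
\]
Moreover, $\alpha\mapsto q^m\alpha$ is injective on the set of $\alpha\in\T^R$ for which the left hand side is at least $C\min\{Y,X/Y\}^{-r/2}$.
\end{corollary}

\begin{proof}
The inequality follows from Lemma~\ref{lem.positive}(ii), used $m$ times, and Lemma~\ref{lem.shrink}(i). Two distinct points with the same image differ by some $a/q^h$ with $1\leq h\leq m$ and $a\not\equiv0\pmod q$. The same two lemmas give
\[
\Psi(q^{-h}a\cdot\bm\Theta;X,\dots,X)\ll\Psi(q^{-1}a\cdot\bm\Theta;Y,\dots,Y,X,\dots,X),
\]
where $Y$ occurs $h-1<m$ times. Take $B=\min\{Y,X/Y\}$. Then $A^*\geq X$ and $B\leq q\leq2X$, so the last sum is $O(B^{-r})$ by Proposition~\ref{prop.aux}. We conclude by Lemma~\ref{lem.positive}(i) as before.
\end{proof}

\section{The circle method}
Theorem~\ref{thm.main} is trivial for bounded $P_*$, so we assume that $P_*$ is large. Let $\fM(Q,P)$ be the set of $\alpha\in\T^R$ with $|\alpha-a/q|\leq Q/P$ for some positive integer $q\leq Q$ and some $a\in\Z^R$. Let $\fm(Q,P)$ be its complement. Then
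\begin{equation}\label{eq.measM}
\meas\fM(Q,P)\ll Q^{2R+1}P^{-R}.
\end{equation}
We fix $\Delta=1/(4n_1)$. Note that $\Delta<1/L$ and $(2R+3)\Delta<1/2$.

\subsection{The minor arcs}
We begin with the sum $\Psi(\alpha)$, in which both groups of variables have been averaged.

\begin{lemma}\label{lem.Psi}
Let $1\leq Q\leq P_*$, and let $E$ be the set of $\alpha\in\fm(Q,P)$ with $\Psi(\alpha)\geq CP_*^{-g/2}$. Then
\[
\int_E\Psi(\alpha)^{1/(KL)}\,d\alpha\ll P^{-R}Q^{-\delta}.
\]
\end{lemma}

\begin{proof}
Put $B=Q^{1/(2dR)}$. We first show that $\Psi(\alpha)\ll1/B$ on $\fm(Q,P)$, for which we may take $B$ large. By Lemma~\ref{lem.shrink}(ii) and~\eqref{eq.poisson} it suffices to bound the sums
\[
\sum_vw_B(v)\sum_z\exp\bigl(-\pi(P/B^{d-1})^2|\alpha M(v)-z|_2^2\bigr).
\]
Here $v$ comprises all but one of the arguments of $\bG$, and $M(v)$ is the matrix, with $R$ rows, of the system of linear forms in the remaining argument.

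For each $\beta\neq0$ the equation $\beta M(v)=0$ defines a set of codimension at least $g\geq R$. So some $R\times R$ minor of $M$ is a non-zero polynomial. The $v$ for which this minor vanishes, or for which $|v|>B^2$, contribute $O(1/B)$. For any other $v$, suppose that $\alpha M(v)$ is within $B^d/P$ of an integer vector. Then Cramer's rule gives
\[
|\alpha-a/q|\ll B^{2(d-1)(R-1)+d}/P\quad\text{for some}\quad q\ll B^{2(d-1)R},
\]
contradicting $\alpha\in\fm(Q,P)$. So for these $v$ the sum over $z$ is $O(1/B)$, and the claim follows.

By Lemma~\ref{lem.primes}(i) and Corollary~\ref{cor.level}, the part of $E$ on which $\tau\leq\Psi<2\tau$ has measure $O(P^{-R}\tau^{-2(d-1)R/g})$. By~\eqref{eq.g} we have $2(d-1)R/g<1/(KL)$. The lemma follows on summing over dyadic $\tau\ll1/B$.
\end{proof}

For the rest of this subsection we assume that
\begin{equation}\label{eq.range}
X=Y^b,\qquad b_0\leq b\leq n+1,\qquad\text{where}\quad b_0=\begin{cases}1&\text{if }l\geq2,\\ 2K+1-\frac1{2n}&\text{if }l=1.\end{cases}
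\end{equation}
We take $Q=Y^\Delta$, and write $\fM=\fM(Q,P)$ and $\fm=\fm(Q,P)$. Put $r=g-lR$. Since $2KL\geq l+2$, we have
\begin{equation}\label{eq.r}
r>(2dKL-l-2)R\geq2(d-1)KLR.
\end{equation}
We call $y$ \emph{regular} if $\rho(y)\geq r$, and \emph{degenerate} if $\rho(y)<r$ and $j(y)\geq1$. The remaining $y$ have $j(y)=0$.

\begin{lemma}\label{lem.degenerate}
The number of solutions counted by $N(X,Y)$ with $y$ degenerate is
\[
O\bigl(X^{n_1}Y^{n_2}(P^{-R}+Y^{-n})Y^{-\delta}\bigr).
\]
\end{lemma}

\begin{proof}
Fix the values $\rho=\rho(y)<r$ and $j=j(y)\geq1$. By Lemma~\ref{lem.strata} there are $O(Y^{n_2-c})$ such $y$ with $|y|\leq2Y$, where
\[
c\geq g-\rho\geq lR+1,\qquad\text{and}\qquad c\geq n-j\ \text{ if }j<R.
\]
The number of solutions $x$ for a given $y$ is $X^{n_1}f_y$, where $f_y=\int_{\T^R}S_y$. Clearly $f_y\ll X^{-j}$. We also have
\[
f_y\ll X^\varepsilon\int_{\T^R}\psi_y^{1/K}\ll X^{2\varepsilon}\bigl(X^{-kR}+X^{-\rho/(2K)}\bigr).
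\]
This is trivial if $\rho=0$. Otherwise, by Lemma~\ref{lem.primes}(ii) and Corollary~\ref{cor.level}, a dyadic level $CX^{-\rho/2}\leq\tau\ll1$ of $\psi_y$ contributes $O(X^{-kR}\tau^{1/K-2(k-1)R/\rho})$, and it is enough to evaluate this at the two extreme values of $\tau$.

Now $Y^{-c}X^{-kR}\leq P^{-R}Y^{-1}$. It remains to show that
\[
\kappa:=c+b\max\{j,\rho/(2K)\}\geq\min\{n,(kb+l)R\}+\delta.
\]
Suppose first that $b\geq2K+1-1/(2n)$. The maximum is at most $n$, so
\[
\kappa\geq c+(2K+1)\max\{j,\rho/(2K)\}-\tfrac12.
\]
If $j<R$, this is at least $n+2Kj-\frac12$. If $j=R$, it is at least $c+\rho+R-\frac12$. In both cases $\kappa\geq n+\frac12$.

If $b$ is smaller, then $l\geq2$, and~\eqref{eq.g} gives $g>(4dK-2)R\geq d(2K+1)R$. Hence
\[
\kappa\geq\frac{b(c+\rho)}{2K+1}\geq\frac{bg}{2K+1}\geq bdR+\delta\geq(kb+l)R+\delta.\qedhere
\]
\end{proof}

The next proposition is the main step of the proof.

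\begin{proposition}\label{prop.regular}
We have $\displaystyle\E_y\mathbf 1_{y\ \mathrm{regular}}\int_{\fm}|S_y(\alpha)|\,d\alpha\ll P^{-R}Y^{-\delta}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem.weyl}, the points with $\psi_y(\alpha)<CX^{-r/2}$ contribute $O(X^{\varepsilon-r/(2K)})$. If $l\geq2$, then $r/(2K)>2(d-1)R\geq dR$ by~\eqref{eq.r}. If $l=1$, then $r/(2K)>(k+\frac14)R$ by the first inequality in~\eqref{eq.r}, and $b\geq4$. In both cases the contribution is acceptable. Put
\[
\mu(\tau)=\E_y\mathbf 1_{y\ \mathrm{regular}}\meas\{\alpha\in\fm:\psi_y(\alpha)\geq\tau\}.
\]
There are $O(\log X)$ dyadic levels, and $X\leq Y^{n+1}$. So it suffices to prove that
\begin{equation}\label{eq.goal}
\tau^{1/K}\mu(\tau)\ll P^{-R}Y^{-\delta}\qquad(\tau\geq CX^{-r/2}).
\end{equation}
We split the range at $\tau=Y^{-tR}$, where
\[
t=K(d-1)\ \text{ if }l=1,\qquad t=K(d-\tfrac32)\ \text{ if }l\geq2.
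\]

\noindent\textbf{Case 1: $\tau\leq Y^{-tR}$.} Applying Corollary~\ref{cor.level} to each $\bG_y$, we find that
\[
\mu(\tau)\ll X^{-kR}\tau^{-2(k-1)R/r}\leq P^{-R}\tau^{-\theta},\qquad\text{where}\quad\theta=\frac lt+\frac{2(k-1)R}r.
\]
By~\eqref{eq.r},
\[
K\theta<\frac{Kl}t+\frac{k-1}{(d-1)L}.
\]
If $l=1$, the right hand side equals $1$. If $l\geq2$, it is at most $(l+\frac12(k-1))/(d-\frac32)\leq1$. So $\theta<1/K$, and~\eqref{eq.goal} follows.

\medskip
\noindent\textbf{Case 2: $\tau>Y^{-tR}$.} Put $X_0=Y$ if $b\geq1+1/L$, and $X_0=X$ otherwise. Let $P_0$, $\fm_0$, $\psi_{0,y}$ and $\Psi_0$ be defined like $P$, $\fm$, $\psi_y$ and $\Psi$, with $X_0$ in place of $X$ and with the same $Q$. We claim that for regular $y$ and some constant $c_0>0$,
\begin{equation}\label{eq.transfer}
P^R\meas\{\alpha\in\fm:\psi_y(\alpha)\geq\tau\}\leq P_0^R\meas\{\alpha\in\fm_0:\psi_{0,y}(\alpha)\geq c_0\tau\}.
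\end{equation}

To prove this we may assume $X/Y\geq Y^{1/L}$. By Lemma~\ref{lem.primes}(ii) there is a prime $q\in[X/Y,2X/Y]$ that is $r$-good for $\bG_y$, and $q>Q$. By~\eqref{eq.r} we have $r/(2L)>tR$. So Corollary~\ref{cor.inject} shows that $\alpha\mapsto q^k\alpha$ is injective on
\[
U=\{\alpha\in\T^R:\psi_y(\alpha)\geq Y^{-tR}\}.
\]
On subsets of $U$ this map therefore multiplies measure by $q^{kR}\geq(P/P_0)^R$. The same corollary gives $\psi_{0,y}(q^k\alpha)\gg\psi_y(\alpha)$. It remains to check that $U\cap\fm$ is mapped into $\fm_0$.

We first note that $\fM\subset U$. Let $|\alpha-a/q'|\leq Q/P$ with $q'\leq Q$, and apply~\eqref{eq.poisson} to the last variable in $\psi_y(\alpha)$. Keep only the terms with $q'\mid v_1$, $|v_1|\leq X/Q$ and $|v_2|,\dots,|v_{k-1}|\leq X$. For these, the coefficients of $\alpha\cdot\bG_y(v_1,\dots,v_{k-1},\cdot)$ are within $O(1/X)$ of integers. Hence $\psi_y(\alpha)\gg Q^{-2n_1}=Y^{-1/2}$, and $\alpha\in U$.

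Now let $\alpha\in U$, and suppose that $q^k\alpha=a/q'+\gamma$ with $q'\leq Q$ and $|\gamma|\leq Q/P_0$. Since $q$ is coprime to $q'$, we can solve $q^ka'\equiv a\pmod{q'}$. The point $a'/q'+q^{-k}\gamma$ lies in $\fM\subset U$ and has the same image as $\alpha$. By injectivity it equals $\alpha$, so $\alpha\in\fM$. This proves~\eqref{eq.transfer}.

The right hand side of~\eqref{eq.transfer} does not involve $q$, so we can average over $y$. By Markov's inequality and Lemma~\ref{lem.weyl},
\[
P^R\mu(\tau)\ll Y^\varepsilon P_0^R\int_{\fm_0}\min\{1,\tau^{-1}\Psi_0(\alpha)^{1/L}\}\,d\alpha.
\]
Where $\Psi_0\geq CY^{-g/2}$ we use $\min\{1,z\}\leq z^{1/K}$ and Lemma~\ref{lem.Psi}. Elsewhere the integrand is $O(\tau^{-1}Y^{-g/(2L)})$. Hence
\[
P^R\tau^{1/K}\mu(\tau)\ll Y^\varepsilon\bigl(Q^{-\delta}+P_0^RY^{-\lambda}\bigr),\qquad\text{where}\quad\lambda=\frac g{2L}-\Bigl(1-\frac1K\Bigr)tR.
\]
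If $l=1$, then $b\geq2$ and $P_0=Y^d$, while~\eqref{eq.g} gives
\[
\lambda/R>dK-1-(K-1)(d-1)=d+K-2\geq d.
\]
If $l\geq2$, then $X_0\leq Y^{3/2}$ and $P_0\leq Y^{d+k/2}$, while
\[
\lambda/R>dK-\tfrac12-(K-1)(d-\tfrac32)=d+\tfrac32K-2\geq d+\tfrac k2.
\]
In both cases~\eqref{eq.goal} follows.
\end{proof}

\subsection{The major arcs}
Here we do not assume~\eqref{eq.range}. Put
\[
S_{a,q}=q^{-n_1-n_2}\sum_{x,y\bmod q}e\Bigl(\frac{a\cdot F(x,y)}q\Bigr),\qquad S_\infty(\gamma)=\int_{\cB_1\times\cB_2}e(\gamma\cdot F(x,y))\,dx\,dy,
\]
and
\[
\sigma_Q=\sum_{q\leq Q}\ \sum_{\substack{a\bmod q\\(a,q)=1}}S_{a,q}\int_{|\gamma|\leq Q}S_\infty(\gamma)\,d\gamma.
\]

\begin{lemma}\label{lem.major}
The limit $\sigma=\sigma(\cB_1\times\cB_2)=\lim_{Q\to\infty}\sigma_Q$ exists and is $O(1)$. It is positive under the conditions of Theorem~\ref{thm.main}. For $1\leq Q\leq P_*^\Delta$ we have
\[
\int_{\fM(Q,P)}S(\alpha)\,d\alpha=P^{-R}\bigl(\sigma+O(Q^{-\delta})\bigr).
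\]
If $H\geq1$ and the boxes are altered by sets of measure $O(1/H)$, then $\sigma$ changes by $O(H^{-\delta})$.
\end{lemma}

\begin{proof}
Splitting the variables into residue classes and comparing sums with integrals, as in~\cite[\S5.2]{hoch}, gives
\begin{equation}\label{eq.approx}
S(a/q+\gamma/P)=S_{a,q}S_\infty(\gamma)+O\bigl(q(1+|\gamma|)/P_*\bigr)\qquad(q\leq P_*).
\end{equation}
The arcs are disjoint, so the integral in the lemma equals $P^{-R}(\sigma_Q+O(Q^{2R+3}/P_*))$.

To study $\sigma_Q$ for large $Q$, we apply~\eqref{eq.approx} with the auxiliary choice $X=Y=Q^{2R+4}$. Together with~\eqref{eq.measM} and Lemmas~\ref{lem.weyl} and~\ref{lem.Psi}, this yields
\begin{align*}
\sum_{q\leq2Q}\sum_a\int_{Q<\max\{q,|\gamma|\}\leq2Q}|S_{a,q}S_\infty(\gamma)|\,d\gamma
&=P^R\int_{\fM(2Q,P)\setminus\fM(Q,P)}|S(\alpha)|\,d\alpha+O(Q^{-1})\\
&\ll Q^\varepsilon\bigl(Q^{-\delta}+Q^{2R+1}Y^{-g/(2KL)}\bigr)+Q^{-1}.
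\end{align*}
Since $g\geq2KL$, this is $O(Q^{-\delta})$. Summing dyadically, we see that the sum and integral defining $\sigma$ converge absolutely and that $\sigma=\sigma_Q+O(Q^{-\delta})$. Given absolute convergence, positivity follows in the usual way from Hensel's lemma and the implicit function theorem; see~\cite[\S\S6--7]{birch}.

Altering the boxes changes $\sigma_Q$ by $O(Q^{2R+1}/H)$. The last assertion follows on taking $Q=H^{1/(2R+2)}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.main}: first part}\label{sec.first}
By Lemma~\ref{lem.strata}(ii) with $j=0$ and its symmetric counterpart, the numbers of trivial solutions with $F(\cdot,y)\equiv0$ and with $F(x,\cdot)\equiv0$ are
\begin{equation}\label{eq.trivial}
O(X^{n_1}Y^{n_2-n})\qquad\text{and}\qquad O(X^{n_1-n}Y^{n_2})
\end{equation}
respectively. This proves the bound for $N_0$.

Suppose that $X\geq Y^{n+1}$. A non-trivial solution has $j(y)\geq1$, so $N-N_0\ll X^{n_1-1}Y^{n_2}$. The Hardy--Littlewood term obeys the same bound, and both are absorbed by the error term. The case $Y\geq X^{n+1}$ is identical.

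Suppose next that~\eqref{eq.range} holds. The second quantity in~\eqref{eq.trivial} is then negligible, because $X\geq Y$ and $n>dR$. So the solutions with $j(y)=0$ account for $N_0$, up to an acceptable error. Those with $y$ degenerate are covered by Lemma~\ref{lem.degenerate}. By Proposition~\ref{prop.regular}, the regular $y$ contribute
\[
X^{n_1}\sum_{\substack{y\in Y\cB_2\\y\ \mathrm{regular}}}\int_{\fM}S_y(\alpha)\,d\alpha+O(X^{n_1}Y^{n_2}P^{-R}Y^{-\delta}).
\]
Only $O(Y^{n_2-1})$ vectors $y\in Y\cB_2$ are not regular, so by~\eqref{eq.measM} we may restore them to this sum. Lemma~\ref{lem.major} now gives the theorem.

We have thus proved Theorem~\ref{thm.main} whenever $X\geq Y^{b_0}$ or $Y\geq X^{n+1}$. If $k,l\geq2$, then $b_0=1$, and by symmetry the proof is complete.

\section{Systems of forms of bidegree $(k,1)$}\label{sec.linear}
It remains to treat the case
\[
l=1,\qquad X^{1/b_0}<Y<X^{n+1},\qquad\cB_i\subset[-1,1]^{n_i}.
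\]
As $2K\geq k+2$, the hypothesis~\eqref{eq.hyp} gives
\begin{equation}\label{eq.room}
n-R\geq k(2K+1)R>kb_0R.
\end{equation}
Hence there are constants $\eta_0,\delta>0$ such that
\begin{equation}\label{eq.floor}
Z^{-n}\ll(X^kZ)^{-R}X^{-\delta}\qquad\text{whenever }Z\gg X^{1/b_0-\eta_0}.
\end{equation}

Write $F(x,y)=J(x)y$, where $J(x)$ is an $R\times n_2$ matrix. For $0<j<R$, the solutions with $\operatorname{rank}J(x)=j$ number $O(X^{n_1-n+j}Y^{n_2-j})$, by the symmetric counterpart of Lemma~\ref{lem.strata}(ii). If $Y\geq X^2$, then $X^{-n+j}Y^{-j}\leq P_*^{-n-1}$. If $Y\leq X^2$, then $X^{-n+j}\leq X^{-(k+2)R-1}\leq P^{-R}X^{-1}$ by~\eqref{eq.room}. So these solutions are negligible. By~\eqref{eq.trivial} and~\eqref{eq.floor}, the solutions with $J(x)=0$ account for $N_0$, up to an acceptable error.

Let $\mathcal X$ be the set of integer points $x\in X\cB_1$ with $\operatorname{rank}J(x)=R$. For a box $\cB$, let $N^\circ(\cB)$ count the solutions with $x\in\mathcal X$ and $y\in Y\cB$. We have to show that
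\begin{equation}\label{eq.last}
N^\circ(\cB_2)=X^{n_1}Y^{n_2}P^{-R}\bigl(\sigma(\cB_1\times\cB_2)+O(X^{-\delta})\bigr).
\end{equation}
The set $\mathcal X$ omits only $O(X^{n_1-1})$ points of $X\cB_1$. By~\eqref{eq.measM}, the formula in Lemma~\ref{lem.major} therefore remains true when $x$ is restricted to $\mathcal X$.

\subsection{A monotonicity property}
For $A>0$ define
\[
\phi_A(h)=A^{-n_2}\prod_{i=1}^{n_2}\max\{0,1-|h_i|/A\},\qquad\Phi_A(\alpha)=X^{-n_1}\sum_{x\in\mathcal X}\sum_{h\in\Z^{n_2}}\phi_A(h)e(\alpha\cdot J(x)h).
\]
The Fej\'er weight $\phi_A$ is positive definite, so every sum over $h$ here is non-negative.

\begin{lemma}\label{lem.mono}
For every positive integer $q$ we have $\int_{\T^R}\Phi_A\leq q^{-R}\int_{\T^R}\Phi_{A/q}$.
\end{lemma}

\begin{proof}
For $x\in\mathcal X$ the lattice $\Lambda=\Z^{n_2}\cap\ker J(x)$ has rank $n_2-R$. By positive definiteness, the sum of $\phi_A$ over a coset of $q\Lambda$ in $\Lambda$ is at most its sum over $q\Lambda$. There are $q^{n_2-R}$ cosets, and $\phi_A(qh)=q^{-n_2}\phi_{A/q}(h)$. So $\sum_\Lambda\phi_A\leq q^{-R}\sum_\Lambda\phi_{A/q}$, and we sum this over $x$.
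\end{proof}

This inequality loses no constant factor. We can therefore subtract the major arcs from it and obtain a bound for the minor arcs.

\begin{lemma}\label{lem.fejer}
There is a constant $\eta>0$ with the following property. Put $H=X^\eta$, $A=\lceil Y/H\rceil$ and $Q=X^{\Delta/(2b_0)}$. Then $QH\leq P_*^\Delta$ and
\[
\int_{\fm(QH,P)}\Phi_A(\alpha)\,d\alpha\ll P^{-R}X^{-\delta}.
\]
\end{lemma}

\begin{proof}
We take $\eta\leq\eta_0$ small. Until the last line, $\delta$ does not depend on $\eta$. Let $q=\lceil AX^{-1/b_0}\rceil$ and $Y_0=A/q$. Then $\frac12X^{1/b_0-\eta}\leq Y_0\leq X^{1/b_0}$, and $QH\leq Y_0^\Delta\leq P_*^\Delta$.

For $z\in[0,1]^{n_2}$ let $\mathcal C_z=\prod_i[-z_i,z_i]$. For any $Z>0$, the function $Z^{n_2}\phi_Z$ is the average over $z$ of the indicator function of $Z\mathcal C_z$. Let $\bar\sigma$ be the average of $\sigma(\cB_1\times\mathcal C_z)$. By Section~\ref{sec.first}, Theorem~\ref{thm.main} holds for the pair $(X,Y_0)$, uniformly in the boxes. In view of~\eqref{eq.floor} it gives
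\[
\int_{\T^R}\Phi_{Y_0}\leq(X^kY_0)^{-R}\bigl(\bar\sigma+O(X^{-\delta})\bigr).
\]
Lemma~\ref{lem.mono} now yields
\[
\int_{\T^R}\Phi_A\leq(X^kA)^{-R}\bigl(\bar\sigma+O(X^{-\delta})\bigr).
\]
On the other hand, Lemma~\ref{lem.major} for the pair $(X,A)$, averaged over $z$, gives
\[
\int_{\fM(Q,X^kA)}\Phi_A=(X^kA)^{-R}\bigl(\bar\sigma+O(X^{-\delta})\bigr).
\]
We subtract, and use that $\Phi_A\geq0$ and $\fM(Q,X^kA)\subset\fM(QH,P)$. The integral in the lemma is then $O(P^{-R}H^RX^{-\delta})$, and it remains to choose $\eta\leq\delta/(2R)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.main}: conclusion}
Let $H$, $A$ and $Q$ be as in Lemma~\ref{lem.fejer}. Since $A$ is an integer, $\sum_h\phi_A(h)=1$. For a box $\cB\subset[-\frac32,\frac32]^{n_2}$ put
\[
\widetilde N(\cB)=\sum_h\phi_A(h)N^\circ(\cB+h/Y)=\int_{\T^R}\sum_{x\in\mathcal X}\sum_{y\in Y\cB}e(\alpha\cdot J(x)y)\sum_h\phi_A(h)e(\alpha\cdot J(x)h)\,d\alpha.
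\]
The integrand is $O(X^{n_1}Y^{n_2}\Phi_A(\alpha))$, so Lemma~\ref{lem.fejer} controls the contribution of $\fm(QH,P)$. On $\fM(QH,P)$ we apply Lemma~\ref{lem.major} for each $h$ separately. We obtain
\[
\widetilde N(\cB)=X^{n_1}Y^{n_2}P^{-R}\Bigl(\sum_h\phi_A(h)\,\sigma\bigl(\cB_1\times(\cB+h/Y)\bigr)+O(X^{-\delta})\Bigr).
\]
Let $\cB^+$ and $\cB^-$ be obtained by moving every face of $\cB_2$ outwards and inwards, respectively, by $A/Y\ll1/H$. For $|h|\leq A$ we have $\cB^-+h/Y\subset\cB_2\subset\cB^++h/Y$. Therefore
\[
\widetilde N(\cB^-)\leq N^\circ(\cB_2)\leq\widetilde N(\cB^+).
\]
Each of the boxes $\cB^\pm+h/Y$ differs from $\cB_2$ by a set of measure $O(1/H)$. The last assertion of Lemma~\ref{lem.major} now gives~\eqref{eq.last}, and Theorem~\ref{thm.main} is proved.\qed

\end{document}
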